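\documentclass[12pt]{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{Proof}{\smallskip\noindent{\sf Proof: }}{\qed\medskip}
\newenvironment{definition}{\smallskip\noindent{\sf Definition: }}{\medskip}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\snk}{\Sigma_{n,k}}

\begin{document}
\title[Complexes of not $2$-connected graphs]{Complexes of not $2$-Connected Graphs: Tree Bounds, Virial Series and Shellability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complex of not $2$-connected graphs, which comes from Vassiliev's theory of knot invariants, can be formed inside any connected graph $G$. We show that its total Betti number, over any field, is at most the number of spanning trees of $G$. This gives a version of Penrose's tree-graph inequality for $2$-connected graphs. As a consequence, the virial series of a gas with a repulsive pair potential converges for densities up to $1/(eC)$, where $C$ is the integral of the absolute value of the Mayer function. The best general bound known to us was Groeneveld's $0.2379/C$, from 1967. We also prove that the lattices of block-closed graphs are shellable, as conjectured by Babson, Bj\"orner, Linusson, Shareshian and Welker.
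\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the simplicial complex $\Delta^2(G)$ formed by the edge sets of those spanning subgraphs of a graph $G$ that are not $2$-connected. For the complete graph $K_n$ its homology enters Vassiliev's construction of knot invariants \cite{Vas}. Babson, Bj\"orner, Linusson, Shareshian and Welker \cite{BBLSW}, and independently Turchin \cite{Tur}, found that in this case almost everything cancels: the total Betti number is only $(n-2)!$. A basis was given by Shareshian \cite{Sha}. We show that a comparable cancellation takes place in every graph. If $v$ is any vertex of a connected graph $G$ and $\tau$ counts spanning trees, then
\[
\sum_j \dim \widetilde H_j(\Delta^2(G))\ \le\ \deg(v)\,\tau(G-v)\ \le\ \tau(G).
\]

Our motivation for leaving the complete graph comes from statistical mechanics. Mayer \cite{May} expanded the pressure of a gas in two ways. The expansion in the activity is a sum over connected graphs. The expansion in the density, called the virial series, is a sum over $2$-connected graphs. For a hard-core interaction the integrand of a virial coefficient is, up to sign, the reduced Euler characteristic of $\Delta^2(G)$, where $G$ records which particles overlap. This number is the star content of Ree and Hoover \cite{RH}.

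The activity series is controlled by Penrose's inequality \cite{Pen}, which bounds the sum over connected graphs by a sum over trees. For repulsive potentials it gives the radius of convergence $1/(eC)$. We know of no earlier inequality of this kind for $2$-connected graphs. The virial series has instead been estimated by inverting the activity series \cite{LP,Gro,RT,NF,JKT}, which gives smaller constants; see Table 1. The cancellations among $2$-connected graphs have been explained directly for two exactly solvable gases by Tate \cite{Tat}. In Section \ref{virial} we deduce from our bound that Penrose's inequality holds for $2$-connected graphs as well. So do its usual consequences, the radius $1/(eC)$ and the Koteck\'y--Preiss criterion \cite{KP}, with the density in place of the activity.

The bound is proved in Section \ref{tree}. As in \cite{BBLSW}, we delete a vertex and examine its neighbors and the components that remain. Treating the neighbors in a fixed order is a device familiar from Weitz \cite{Wei} and from Michelen and Perkins \cite{MP}. The resulting recursion passes to a relative homology group at each vertex, and so seems to cost a factor of two each time. The new point is that this cost disappears if one counts generators of persistent homology \cite{ZC} instead of dimensions.

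In Section \ref{shell} we return to complete graphs and hypergraphs. The complex of not $2$-connected $k$-uniform hypergraphs on $n$ vertices is modeled in \cite{BBLSW} by a lattice $\snk$ of block-closed graphs. Conjecture 9.6 of that paper states that $\snk$ is shellable; see \cite{Jon} for related work on $k=2$. We prove the conjecture for all $n$ and $k$, using the recursive atom orderings of Bj\"orner and Wachs \cite{BW}. That section does not depend on the preceding two.

\section{Preliminaries}

Graphs are finite, without loops or multiple edges. Their vertices are integers and hence linearly ordered. We write $G-v$ for the graph obtained by deleting the vertex $v$, and $G[W]$ for the subgraph induced on $W$. A spanning subgraph is identified with its edge set. A graph is called {\it $2$-connected} if it has at least two vertices, is connected, and remains connected when any one vertex is deleted. In particular, a single edge counts as $2$-connected.

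\begin{definition}
$\Delta^1(G)$ is the complex of disconnected spanning subgraphs of $G$, and $\Delta^2(G)$ is the complex of spanning subgraphs that are not $2$-connected.
\end{definition}

Homology has coefficients in an arbitrary field $\FF$, and $H(X)$ denotes the direct sum of all homology groups of a chain complex $X$. Let $\mathcal U$ be a family of subsets of a finite set $E$ that is closed under taking supersets. We write $C(\mathcal U)$ for the chain complex with basis $\mathcal U$, graded by cardinality, whose differential is the usual signed sum of all ways of removing one element. Terms that leave $\mathcal U$ are set to zero. If $E\ne\emptyset$, the full simplex on $E$ is acyclic, and therefore
\begin{equation}\label{shift}
H_j(C(\mathcal U))\cong \widetilde H_{j-2}(2^E\setminus \mathcal U).
\end{equation}

Let us recall what is known.

\begin{proposition}\label{known}
Let $n\ge3$.
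\begin{itemize}
\item[(i)] If $G$ is a connected graph on $n$ vertices, then $\Delta^1(G)$ is homotopy equivalent to a wedge of at most $\tau(G)$ spheres of dimension $n-3$.
\item[(ii)] $\Delta^2(K_n)$ is homotopy equivalent to a wedge of $(n-2)!$ spheres of dimension $2n-5$.
\end{itemize}
\end{proposition}

In (i) the spheres correspond to the spanning trees without broken circuits; see \cite{Bjo}. Part (ii) is \cite[Theorem 3.1]{BBLSW}. The general tools that we use are collected in Section \ref{tools}.

\section{Homology of $\Delta^2(G)$}\label{tree}

The main theorem extends the bound in Proposition \ref{known}(i) from connectivity to $2$-connectivity.

\begin{theorem}\label{main}
Let $G$ be a graph with at least one edge, and let $v$ be a vertex of $G$. Then
\[
\sum_j\dim\widetilde H_j(\Delta^2(G);\FF)\ \le\ \deg(v)\,\tau(G-v).
\]
\end{theorem}

\noindent{\sf Remark:} The right-hand side is the number of spanning trees of $G$ in which $v$ is a leaf. If $G$ is connected and has at least three vertices, the proof allows $\deg(v)$ to be replaced by $\deg(v)-1$. Equality then holds for cycles.

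\medskip

We prove a stronger statement, which is suited to induction. It needs the following definitions.

\begin{definition}
A {\it tower} $X$ is a sequence $X_0\to X_1\to\cdots$ of finite-dimensional chain complexes and chain maps, in which all but finitely many maps are isomorphisms. Its number of {\it births} is
\[
b(X)=\dim H(X_0)+\sum_{t\ge1}\dim\operatorname{coker}\bigl(H(X_{t-1})\to H(X_t)\bigr).
\]
\end{definition}

\begin{definition}
An {\it anchored graph} consists of a graph $G$, a root $v\in V(G)$, and a finite set $A$ of {\it anchors}. Each anchor is attached to a vertex of $G$ and carries a {\it time} in $\{0,1,2,\dots\}$. A vertex may carry several anchors. A set $H\subseteq E(G)\cup A$ is {\it firm} if
\begin{itemize}
\item[(F1)] the edges in $H$ form a connected spanning subgraph of $G$, and
\item[(F2)] for each vertex $c$, every component of $H-c$ contains $v$ or a vertex that carries an anchor belonging to $H$.
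\end{itemize}
The {\it tower of the anchored graph} is $X_0\subseteq X_1\subseteq\cdots$, where $X_t=C(\mathcal U_t)$ and $\mathcal U_t$ consists of the firm sets all of whose anchors have time at most $t$.
\end{definition}

One may think of the anchors as edges to an extra vertex $*$. Then $H$ is firm exactly when it is $2$-connected after the edge $v*$ is added.

\begin{lemma}\label{key}
The tower $X$ of any anchored graph $(G,v,A)$ satisfies $b(X)\le\tau(G)$.
\end{lemma}

Let us first see that this suffices.

\smallskip\noindent{\sf Proof of Theorem \ref{main}:}
Let $\mathcal B$ be the family of $2$-connected spanning subgraphs of $G$. By \eqref{shift} we must bound $\dim H(C(\mathcal B))$. Filter $C(\mathcal B)$ by the largest neighbor $u$ of $v$ in the subgraph. There is one step of the filtration for each of the $\deg(v)$ possible values of $u$.

For fixed $u$, make $G-v$ into an anchored graph with root $u$, by regarding each edge $vw$ of $G$ with $w<u$ as an anchor of time $0$ at $w$. A subgraph $H$ in which $u$ is the largest neighbor of $v$ is $2$-connected if and only if $H\setminus\{vu\}$ is firm. So the quotient belonging to $u$ is, up to a shift of degree, the complex $X_0$ of this anchored graph. By Lemma \ref{key}, its homology has dimension at most $\tau(G-v)$. Summing over $u$ gives the theorem. \qed

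\medskip

The proof of Lemma \ref{key} uses three properties of births. The third is the reason for introducing towers.

\begin{lemma}\label{births}
\begin{itemize}
\item[(i)] If $0\to X'\to X\to X''\to0$ is an exact sequence of towers, then $b(X)\le b(X')+b(X'')$.
\item[(ii)] If $Z_t=X_t\otimes Y_t$ for all $t$, then $b(Z)\le b(X)\,b(Y)$.
\item[(iii)] If $X$ is a tower of inclusions and $Y_t=X_{t+1}/X_0$ for all $t\ge0$, then $b(Y)\le b(X)$.
\end{itemize}
\end{lemma}

\begin{Proof}
Regard $M(X)=\bigoplus_tH(X_t)$ as a graded module over $\FF[z]$, where $z$ acts by the maps of the tower. Then $b(X)=\dim M(X)/zM(X)$ is the least number of generators of $M(X)$, and these can be chosen homogeneous in $t$.

(i) By the long exact sequence, $M(X)$ is an extension of a submodule of $M(X'')$ by a quotient of $M(X')$. Since $\FF[z]$ is a principal ideal domain, a submodule needs no more generators than the module containing it.

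(ii) We have $H(Z_t)=H(X_t)\otimes H(Y_t)$ by the K\"unneth formula. For generators $x\in H(X_r)$ and $y\in H(Y_s)$, take the tensor product of their images at time $\max(r,s)$. These products generate $M(Z)$.

(iii) Let $K_t$ and $Q_t$ be the kernel and the cokernel of $H(X_0)\to H(X_{t+1})$. The long exact sequences give an exact sequence of modules
\[
0\to\bigoplus_tQ_t\to M(Y)\to\bigoplus_tK_t\to0 .
\]
Put $b_0=\dim H(X_0)$. The first module is generated by the images of the $b(X)-b_0$ generators of $M(X)$ of positive degree. The spaces $K_t$ form an increasing sequence of subspaces of $H(X_0)$, so the last module needs at most $b_0$ generators.
\end{Proof}

\noindent{\sf Proof of Lemma \ref{key}:}
We use induction on $|V(G)|$ and proceed in three steps. The argument includes the case $V(G)=\{v\}$, where the partition $\pi$ below is empty.

\medskip\noindent{\sf Step 1:} A filtration of $X$.

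For $H\subseteq E(G)\cup A$, let $\pi$ be the partition of $V(G)\setminus\{v\}$ into the components of $H-v$. For $W\in\pi$, let $H_W$ consist of the members of $H$ that are incident with a vertex of $W$. Then $H$ is firm if and only if the following hold for every $W\in\pi$.
\begin{itemize}
\item[(a)] $H_W$ contains an edge at $v$.
\item[(b)] $H_W$ contains an anchor.
\item[(c)] For each $c\in W$, every component of $H[W]-c$ has a vertex that is joined to $v$ in $H$ or carries an anchor of $H$.
\end{itemize}
Indeed, (a) is (F1), (b) is (F2) for the vertex $v$, and (c) is (F2) for the remaining vertices. The anchors attached to $v$ play no role in these conditions.

For firm $H$, let $u_W$ be the largest neighbor of $v$ in $W$ in the graph $H$. Call $(\pi,(u_W)_{W\in\pi})$ the {\it type} of $H$. Suppose that an element is removed from $H$ and the result is still firm. Then the type stays the same, or $\pi$ gains a part, or $\pi$ stays the same and some $u_W$ decreases. Hence a suitable linear order on the types defines a filtration of $X$ by subtowers, with one quotient for each type.

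\medskip\noindent{\sf Step 2:} The quotients.

Let $W\subseteq V(G)\setminus\{v\}$, and let $u\in W$ be a neighbor of $v$ in $G$. Make $G[W]$ into an anchored graph with root $u$ and with the following anchors:
\begin{itemize}
\item an anchor of time $0$ at $w$ for each edge $vw$ of $G$ with $w\in W$ and $w<u$;
\item an anchor of time $t+1$ at $w$ for each anchor in $A$ of time $t$ at $w\in W$.
\end{itemize}
Let $X^{W,u}$ be its tower, and put $Y^{W,u}_t=X^{W,u}_{t+1}/X^{W,u}_0$.

Suppose that $u=u_W$. Then $H_W\setminus\{vu\}$ is a set of edges and anchors of this new anchored graph. It is firm exactly when $H[W]$ is connected and (c) holds. Condition (b) says that it contains an anchor of positive time, that is, that it is not a basis element of $X^{W,u}_0$. The possible sets $H_W$ at time $t$ therefore form the basis of $Y^{W,u}_t$.

Let $S_t$ be the chain complex of all sets of anchors at $v$ of time at most $t$. The differential of a quotient of our filtration retains only the removals that preserve firmness and type. So the quotient of type $(\pi,(u_W))$ is, up to a shift of degree,
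\[
S\otimes\bigotimes_{W\in\pi}Y^{W,u_W}.
\]

\medskip\noindent{\sf Step 3:} Counting births.

The homology of $S_t$ is $\FF$ until an anchor at $v$ appears, and is zero from then on. Hence $b(S)\le1$. By Lemma \ref{births}(iii) and the inductive hypothesis,
\[
b(Y^{W,u})\le b(X^{W,u})\le\tau(G[W]).
\]
Write $N(v)$ for the set of neighbors of $v$ in $G$. Parts (i) and (ii) of Lemma \ref{births} now give
\[
b(X)\ \le\ \sum_\pi\prod_{W\in\pi}|N(v)\cap W|\;\tau(G[W]).
\]
A spanning tree of $G$ amounts to a partition $\pi$ of $V(G)\setminus\{v\}$, a spanning tree on each part, and one edge from $v$ to each part. So the right-hand side equals $\tau(G)$. \qed

\section{The Euler characteristic and the virial series}\label{virial}

Passing to Euler characteristics gives the tree-graph inequality. Let $\mathcal B_n$ be the set of $2$-connected graphs on $\{0,1,\dots,n\}$, and let $\mathcal T_n$ be the set of trees on these vertices in which $0$ is a leaf.

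\begin{theorem}\label{ineq}
Let $n\ge1$, and let $-1\le f_{ij}\le0$ for $0\le i<j\le n$. Then
\[
\Bigl|\sum_{H\in\mathcal B_n}\ \prod_{ij\in H}f_{ij}\Bigr|\ \le\ \sum_{T\in\mathcal T_n}\ \prod_{ij\in T}|f_{ij}| .
\]
\end{theorem}

\begin{Proof}
For every graph $G$ on $\{0,\dots,n\}$ we have
\[
\Bigl|\sum_{H\in\mathcal B_n,\ H\subseteq G}(-1)^{|H|}\Bigr|\ \le\ |\{T\in\mathcal T_n: T\subseteq G\}| .
\]
This is trivial if $G$ has no edges, and otherwise follows from Theorem \ref{main} and \eqref{shift}. Now choose $G$ at random, including each edge $ij$ independently with probability $|f_{ij}|$. The expectation of the sum on the left is $\sum_{H\in\mathcal B_n}\prod_{ij\in H}f_{ij}$, and the expectation of the right-hand side is the sum over trees in the theorem.
\end{Proof}

Let $\Omega$ be a measurable space, and let $f:\Omega\times\Omega\to[-1,0]$ be symmetric and measurable. Put
\[
D(x_0,\dots,x_n)=\sum_{H\in\mathcal B_n}\ \prod_{ij\in H}f(x_i,x_j).
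\]
These are the coefficients of the density expansion for an arbitrary repulsive gas, which may be inhomogeneous or have many species.

\begin{corollary}\label{kp}
Let $\rho$ be a $\sigma$-finite measure on $\Omega$, and let $a:\Omega\to[0,\infty)$ be measurable. Assume that
\[
\int|f(x,y)|\,e^{a(y)}\rho(dy)\le a(x)\quad\text{for all }x .
\]
Then for all $x$,
\[
\sum_{n\ge1}\frac1{n!}\int|D(x,x_1,\dots,x_n)|\,\rho(dx_1)\cdots\rho(dx_n)\ \le\ a(x).
\]
\end{corollary}

\begin{Proof}
Put $t_0=0$ and $t_{m+1}(x)=\int|f(x,y)|e^{t_m(y)}\rho(dy)$. By induction, $t_m\le a$. By the exponential formula, $t_m(x)$ is the series in the statement with $|D|$ replaced by the sum of $\prod_{ij\in T}|f(x_i,x_j)|$ over those $T\in\mathcal T_n$ whose vertices all lie within distance $m$ of $0$. Let $m\to\infty$ and apply Theorem \ref{ineq}.
\end{Proof}

The hypothesis is the Koteck\'y--Preiss condition for the activity series. The corresponding result of Jansen, Kuna and Tsagkarogiannis \cite{JKT} for repulsive interactions needs $e^{2a(y)}$ in place of $e^{a(y)}$.

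We now specialize to a homogeneous gas. Let $\phi:\RR^d\to[0,\infty]$ be an even measurable pair potential, into which the inverse temperature has been absorbed. Put $f(x,y)=e^{-\phi(x-y)}-1$, and assume that $C=\int|f(0,y)|\,dy$ is positive and finite. Define
\[
\beta_n=\frac1{n!}\int D(0,x_1,\dots,x_n)\,dx_1\cdots dx_n .
\]
Let $p(z)$ be the infinite-volume pressure at activity $z$, and let $\rho=zp'(z)$ be the density. For sufficiently small $\rho$ one has Mayer's formulas \cite{May,LP}
\begin{equation}\label{mayer}
z=\rho\,\exp\Bigl(-\sum_{n\ge1}\beta_n\rho^n\Bigr),\qquad
p=\rho-\sum_{n\ge1}\frac n{n+1}\,\beta_n\rho^{n+1}.
\end{equation}
The second of these is the virial series.

\begin{theorem}\label{radius}
For all $n\ge1$,
\[
|\beta_n|\le \frac{n^{n-1}}{n!}\,C^n .
\]
Both series in \eqref{mayer} converge absolutely for $|\rho|\le1/(eC)$. For $0\le\rho<1/(eC)$ they give the true activity and pressure at density $\rho$.
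\end{theorem}

\begin{Proof}
There are $n^{n-1}$ trees in $\mathcal T_n$, and the integral belonging to each of them is $C^n$. So the bound follows from Theorem \ref{ineq}. The series $T(x)=\sum n^{n-1}x^n/n!$ converges for $|x|\le1/e$, and satisfies $T(x)=xe^{T(x)}$ and $T(1/e)=1$. This proves convergence.

Let $z(\rho)$ and $P(\rho)$ denote the right-hand sides in \eqref{mayer}. For $0\le\rho<1/(eC)$ we have
\[
0\le z(\rho)\le\rho\,e^{T(C\rho)}=T(C\rho)/C<1/C .
\]
By Proposition \ref{mp}, the functions $z(\rho)\,p'(z(\rho))-\rho$ and $p(z(\rho))-P(\rho)$ are real analytic on this interval. They vanish near $0$, and hence throughout.
\end{Proof}

The following table lists lower bounds on $C$ times the radius of convergence that hold for all repulsive potentials. Bounds that use the shape of the potential can be found in \cite{NF}.

\[
\begin{array}{|l||c|}
\hline
\text{Lebowitz--Penrose \cite{LP}}&0.1447\\ \hline
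\text{Jansen--Kuna--Tsagkarogiannis \cite{JKT}}&0.1839\\ \hline
\text{Groeneveld \cite{Gro}, Ramawadh--Tate \cite{RT}}&0.2379\\ \hline
\text{Theorem \ref{radius}}&0.3678\\ \hline
\end{array}
\]
\centerline{{\sf Table 1:} Convergence of the virial series}

\section{Shellability of the lattices $\snk$}\label{shell}

Fix $n\ge k\ge2$. The lattice $\snk$ consists of the graphs on $[n]=\{1,\dots,n\}$ in which every block is an isolated vertex or a clique of size at least $k$, ordered by inclusion. Its proper part is homotopy equivalent to the complex $\Delta^2_{n,k}$ of not $2$-connected $k$-uniform hypergraphs \cite[Theorem 5.3]{BBLSW}.

\begin{theorem}\label{shellable}
The lattice $\snk$ is CL-shellable.
\end{theorem}

From now on isolated vertices count as components but not as blocks. Thus an element $x\in\snk$ is a family of sets of size at least $k$ whose incidence graph with $[n]$ is a forest. We have $x\le y$ exactly when each block of $x$ lies in a block of $y$. Two blocks of the same element share at most one vertex.

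By \cite[Lemma 5.4]{BBLSW}, the elements covering $x$ arise from the following {\it moves at $x$}.
\begin{itemize}
\item A {\it merger} $[B,B']$ replaces two blocks with a common vertex by their union.
\item An {\it insertion} $[E]$ adds a $k$-set $E$ that meets each component at most once.
\item An {\it extension} $[B,v]$, allowed only for $k\ge3$, replaces a block $B$ by $B+v=B\cup\{v\}$, where $v$ lies outside the component of $B$.
\end{itemize}
We identify a move $a$ with its result and write $D_a$ for its new block. For $y\ge x$ we have $a\le y$ if and only if $D_a$ lies in a block of $y$. Insertions and extensions are called {\it connecting} moves.

Let $w\ne w'$ lie in one component of $x$. The {\it route} from $w$ to $w'$ is the sequence of blocks on the path from $w$ to $w'$ in the incidence forest. Its {\it turns} are the mergers of consecutive blocks. Only its first block contains $w$, and nonconsecutive blocks are disjoint.

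\begin{lemma}\label{route}
Let $x\le y$, and let $Y$ be a block of $y$. If $w,w'\in Y$ lie in one component of $x$, then every block on their route in $x$ is contained in $Y$.
\end{lemma}

\begin{Proof}
Replace each block of the route by the block of $y$ containing it, and suppress consecutive repetitions. This gives a walk without backtracking in the incidence forest of $y$. It must be the path $w,Y,w'$.
\end{Proof}

We give each connecting move a {\it key}:
\[
\kappa[B,v]=(v,0,\min B),\qquad \kappa[E]=(e_1,1,e_2,\dots,e_k),
\]
where $e_1>\dots>e_k$ are the elements of $E$. Keys are compared lexicographically. Replacing a vertex of $E$ by a smaller one lowers the key of $[E]$.

\begin{definition}
A set $F$ of moves at $x$ is {\it admissible} if it satisfies the following two conditions.
\begin{itemize}
\item[(A1)] If $F$ contains a connecting move, then it contains all connecting moves of smaller key.
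\item[(A2)] If $F$ contains a connecting move, then for any vertices $w'<w$ in one component, the route from $w$ to $w'$ has a turn in $F$ or its first block contains a vertex smaller than $w$.
\end{itemize}
For a move $a\notin F$, let $F^a$ be the set of moves at $a$ that lie above some member of $F$.
\end{definition}

In the next two lemmas we assume that $a\notin F$, and that both $F$ and $F\cup\{a\}$ are admissible. If $a$ is connecting, it follows that $F$ contains every connecting move of key less than $\kappa(a)$ and none of greater key, and that the conclusion of (A2) holds for $F$.

We will use (A2) through the following consequence of Lemma \ref{route}. Suppose that the conclusion of (A2) holds for $F$, that $Y$ is a block of some $y\ge x$, and that no merger in $F$ lies below $y$. Then:
\begin{itemize}
\item[($\dagger$)] If $w'<w$ lie in $Y$ and in one component of $x$, then some block $B_1\subseteq Y$ of $x$ contains both $w$ and a vertex smaller than $w$.
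\end{itemize}

\begin{lemma}\label{exchange}
If $c\in F$ and $y\ge a,c$, then some $z\in F^a$ satisfies $z\le y$.
\end{lemma}

\begin{Proof}
Suppose first that $a$ or $c$ is a merger, or that at most one component of $x$ meets both $D_a$ and $D_c$. Then $c$ can still be performed after $a$, with each block involved replaced by the block of $a$ containing it. This gives a move $z$ at $a$ with $c\le z\le y$.

So we may assume that $a$ and $c$ are connecting, that two components of $x$ meet both $D_a$ and $D_c$, and that no merger in $F$ lies below $y$. Let $Y$ be the block of $y$ containing $D_c$. Choose a vertex of $D_c$ in each of the two components. Their route in $a$ passes through $D_a$, so $D_a\subseteq Y$ by Lemma \ref{route}. Statement ($\dagger$) applies to $Y$. In each case below we find a move $z\in F^a$ with $D_z\subseteq Y$.

\medskip\noindent{\sf Case 1:} $k=2$.

Write $a=[E]$ and $c=[E']$. Since $\kappa(c)<\kappa(a)$, some $w\in E$ is larger than the vertex of $E'$ in its component. By ($\dagger$), a block $B_1\subseteq Y$ contains $w$ and some $w''<w$. The merger $z=[E,B_1]$ lies above the insertion $[E-w+w'']\in F$.

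\medskip\noindent{\sf Case 2:} $k\ge3$ and $a=[E]$.

If a block $B_1\subseteq Y$ of $x$ meets $E$, choose $e\in E\setminus B_1$. Then $z=[E,B_1]$ lies above $[B_1,e]\in F$.

Otherwise, by Lemma \ref{route}, each component meeting $E$ meets $Y$ in a single vertex. So $c$ is not an extension; say $c=[E']$. Any $e\in E'\setminus E$ is smaller than $\max E$ and lies in a component that misses $E$. The extension $z=[E,e]$ lies above $[E-\max E+e]\in F$.

\medskip\noindent{\sf Case 3:} $k\ge3$ and $a=[B,v]$.

Let $K$ and $K'$ be the components of $x$ containing $B$ and $v$. If $c=[E']$, then $\max E'<v$, and some $e\in E'$ lies outside $K\cup K'$. The extension $z=[B+v,e]$ lies above $[B,e]\in F$.

Now let $c=[B',v']$, so that $(v',\min B')\le(v,\min B)$. If $Y\cap K'$ contains a vertex smaller than $v$, then ($\dagger$) gives a block $B_1\subseteq Y$ containing $v$ and some $v''<v$. In this case $z=[B+v,B_1]$ lies above $[B,v'']\in F$. If $Y\cap K$ contains a vertex smaller than $\min B$, then ($\dagger$) gives a block $B_1\subseteq Y$ that meets $B$ and has $\min B_1<\min B$. In this case $z=[B+v,B_1]$ lies above $[B_1,v]\in F$.

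There remains the possibility that $v=\min(Y\cap K')$ and $\min B=\min(Y\cap K)$. If $v'\in K'$, this forces $v'=v$ and $\min B'=\min B$. Then $B'\ne B$ meets $B$, and $z=[B+v,B']$ lies above $c$. If $v'\in K$, then $\min B\le v'<v$ and $B'\subseteq Y\cap K'$. By Lemma \ref{route}, some block $B_1\subseteq Y$ of $x$ contains $v$, and $z=[B+v,B_1]$ lies above $[B_1,\min B]\in F$.
\end{Proof}

\begin{lemma}\label{inherit}
The set $F^a$ is admissible at $a$.
\end{lemma}

\begin{Proof}
Let $z$ be a connecting move at $a$. If $c\ne a$ is a move at $x$ below $z$, then $D_c\subseteq D_z$, and $D_c$ lies in no block of $a$. In particular $c$ is connecting. Hence there is nothing to prove unless $F$ contains a connecting move, which we now assume.

\medskip\noindent{\sf Step 1:} Condition (A1).

Let $\theta=\kappa(a)$ if $a$ is connecting, and otherwise let $\theta$ be the largest key in $F$. Then $F$ contains all connecting moves of key less than $\theta$ and none of greater key. We check that the same holds for $F^a$.

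If $z$ is an insertion, or extends a block other than $D_a$, then the only possible $c$ is the same move performed at $x$, and it has the same key. Now let $z=[D_a,e]$.
\begin{itemize}
\item If $a=[B,B']$, then $c$ is $[B,e]$ or $[B',e]$. The smaller of their keys is $\kappa(z)$.
\item If $a=[B,v]$, then $c$ is $[B,e]$ or an insertion containing $v$. Such insertions have key greater than $\theta$. So $z\in F^a$ if $e<v$, and $z\notin F^a$ if $e>v$.
\item If $a=[E]$, then $c=[E-u+e]$ for some $u\in E$. So $z\in F^a$ if $e<\max E$, and $z\notin F^a$ if $e>\max E$.
\end{itemize}
In each case $\kappa(z)<\theta$ implies $z\in F^a$, and $\kappa(z)>\theta$ implies $z\notin F^a$.

\medskip\noindent{\sf Step 2:} Condition (A2).

Let $w'<w$ lie in one component of $a$, and assume that their route in $a$ has no turn in $F^a$. Form $y$ from $a$ by merging all blocks of the route into one block $Y$. The moves at $a$ below $y$ are precisely the turns of the route. By Lemma \ref{exchange}, no member of $F$ lies below $y$. In particular ($\dagger$) applies.

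Let $K$ be the component of $w$ in $x$. If $Y\cap K$ contains a vertex smaller than $w$, the block $B_1$ provided by ($\dagger$) lies in the first block of the route, and we are done.

Otherwise $w=\min(Y\cap K)$, and $w'$ lies in another component $K'$ of $x$. Then $a$ is connecting, $D_a$ lies on the route, and $D_a$ meets both $K$ and $K'$. We claim that $u=\min(Y\cap L)$ lies in $D_a$ for every component $L$ of $x$ that meets $D_a$. Suppose not.
\begin{itemize}
\item If $a=[E]$, replace the vertex of $E$ in $L$ by $u$.
\item If $a=[B,v]$ and $v\in L$, take $[B,u]$.
\item If $a=[B,v]$ and $B\subseteq L$, take $[B_1,v]$, where $B_1\subseteq Y$ is a block of $x$ containing $u$. Such a block exists by Lemma \ref{route}.
\end{itemize}
Each choice gives a connecting move below $y$ of key less than $\kappa(a)$. It belongs to $F$, which is a contradiction.

The claim shows that $D_a$ contains $w$, so $D_a$ is the first block of the route. It also shows that $D_a$ contains $\min(Y\cap K')\le w'<w$.
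\end{Proof}

\noindent{\sf Proof of Theorem \ref{shellable}:}
We show by downward induction on $x$ that, for every admissible $F$, the interval $[x,\hat1]$ has a recursive atom ordering in which $F$ comes first. Order the moves at $x$ in four groups:
\begin{itemize}
\item[(1)] the mergers in $F$;
\item[(2)] the connecting moves in $F$, by increasing key;
\item[(3)] the other mergers;
\item[(4)] the other connecting moves, by increasing key.
\end{itemize}
Ties are broken arbitrarily. Every initial segment is admissible, because the conclusion of (A2) is preserved when mergers are added and holds trivially when all mergers are present.

Apply Lemmas \ref{exchange} and \ref{inherit} to each move $a$ and its set of predecessors. Lemma \ref{exchange} is condition (R2) of Proposition \ref{rao}. Lemma \ref{inherit} and the inductive hypothesis give (R1). Taking $x=\hat0$ and $F=\emptyset$ completes the proof. \qed

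\medskip

As pointed out in \cite[Section 9.2]{BBLSW}, shellability has the following consequence. The dimensions come from the lengths of maximal chains, found in \cite[Theorem 5.7]{BBLSW}.

\begin{corollary}
The complex $\Delta^2_{n,k}$ is homotopy equivalent to a wedge of spheres. For $k\ge3$ each sphere has dimension $n-4-t(k-3)$ for some $t$ with $1\le t\le (n-1)/(k-1)$.
\end{corollary}

\section{Final Remarks}

\subsection{The best constant}
We do not know whether $1/e$ is optimal. If $\Omega$ is a single point and $f=-1$, then Proposition \ref{known}(ii) gives $\beta_n=-1/n$. So in the generality of Corollary \ref{kp} the constant cannot exceed $1$.

\medskip\noindent{\sf Question 6.1:} What is the largest $c$ such that the virial series converges for $|\rho|<c/C$ for every repulsive interaction?

\medskip

The proof of Theorem \ref{ineq} reads the numbers $|f_{ij}|$ as probabilities, so it says nothing about potentials with an attractive part.

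\subsection{Higher connectivity}
For the complete graph, the complex of not $3$-connected graphs has total Betti number $(n-3)(n-2)!/2$ by a theorem of Jonsson; see \cite{Jon}. This suggests that the tree bound may extend one step further.

\medskip\noindent{\sf Question 6.2:} Is there a constant $c$ such that, for every $3$-connected graph $G$ on $n$ vertices, the complex of not $3$-connected spanning subgraphs has total Betti number at most $c^n\tau(G)$?

\section{Notation and Tools}\label{tools}

We write $\hat0$ and $\hat1$ for the least and greatest elements of a finite bounded poset, and call the elements covering $\hat0$ its atoms. Shellability is meant in the nonpure sense. If a bounded poset is CL-shellable, then the order complex of its proper part is shellable, and is therefore homotopy equivalent to a wedge of spheres \cite{BW}.

\begin{proposition}[Bj\"orner--Wachs {\cite[Theorem 5.11]{BW}}]\label{rao}
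A finite bounded poset is CL-shellable if it admits a recursive atom ordering. This means that it has length $1$, or that its atoms can be ordered $a_1,\dots,a_m$ so that the following hold.
\begin{itemize}
\item[(R1)] Each interval $[a_j,\hat1]$ admits a recursive atom ordering in which the atoms lying above some $a_i$ with $i<j$ come first.
\item[(R2)] If $i<j$ and $a_i,a_j<y$, then there are $l<j$ and an atom $z$ of $[a_j,\hat1]$ with $a_l<z\le y$.
\end{itemize}
\end{proposition}

The next result is needed only for the last assertion of Theorem \ref{radius}.

\begin{proposition}[Michelen--Perkins \cite{MP}]\label{mp}
For a repulsive pair potential on $\RR^d$ with $0<C<\infty$, the infinite-volume pressure $p(z)$ is analytic at every point of $[0,e/C)$.
\end{proposition}

\end{document}
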